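\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}
\def\E{{\mathbb E}}\def\P{{\mathbb P}}
\def\ga{{\mathfrak a}}\def\gz{{\mathfrak z}}\def\gw{{\mathfrak g}}
\def\cS{{\mathcal S}}\def\cL{{\mathcal L}}\def\cI{{\mathcal I}}

\begin{document}
\title[A cubic and a quadratic equation in ten variables]{The asymptotic formula for a cubic and a quadratic diagonal equation in ten variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the Hardy--Littlewood formula and the smooth Hasse principle for a cubic and a quadratic diagonal equation in ten variables with nonzero coefficients. The proof combines decoupling with a rigidity theorem for stationary random fields.
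\end{abstract}
\maketitle

\section{Introduction}

Given nonzero integers $a_1,b_1,\ldots,a_{10},b_{10}$ and bounded intervals $I_1,\ldots,I_{10}$, let $\mathcal N(N)$ count the integer solutions of
\begin{equation}\label{sys}
a_1x_1^3+\ldots+a_{10}x_{10}^3=b_1x_1^2+\ldots+b_{10}x_{10}^2=0
\end{equation}
with $x_i\in NI_i$. With $e(t)=e^{2\pi it}$, orthogonality gives
$$\mathcal N(N)=\int_{[0,1]^2}f_1\cdots f_{10}\,d\alpha\, d\beta,\qquad f_i=\sum_{x\in NI_i}e(a_i\alpha x^3+b_i\beta x^2).$$
Call a solution \emph{paired} if the indices split into five pairs $\{i,j\}$ with $a_ix_i^3+a_jx_j^3=b_ix_i^2+b_jx_j^2=0$, and let $\mathcal N_0(N)$ count the paired solutions. Write $\mathfrak S$ and $\mathfrak J$ for the singular series and singular integral of \eqref{sys}.

\begin{theorem}\label{main}
As $N\to\infty$ we have
$$\mathcal N(N)=\mathcal N_0(N)+\mathfrak S\mathfrak JN^5+o(N^5).$$
In particular, if \eqref{sys} has a nonsingular solution over $\R$ and over each $\mathbb Q_p$, then it has $\gtrsim N^5$ integer solutions in $[-N,N]^{10}$.
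\end{theorem}

Wooley \cite{W2} proved a quantitative Hasse principle for such pairs in eleven or more variables. With ten variables the main term is only the square root of the number of choices for $x$, and the integral of $|f_1\cdots f_{10}|$ over the minor arcs is just as large. Thus Theorem \ref{main} requires cancellation in the minor arc integral. The closest result is the recent bound of Wooley \cite{W3},
$$\int_{[0,1]^2}\Big|\sum_{x=1}^Ne(\alpha x^3+\beta x^2)\Big|^{10}d\alpha\, d\beta\lesssim_\epsilon N^{5+\epsilon}.$$
We will not use it. A special case of Theorem \ref{main} is that this moment equals $(120+\mathfrak S\mathfrak J+o(1))N^5$. Our argument gives no rate for the error term.

\medskip
The cancellation has a probabilistic source. Let $V$ be the space of real polynomials of degree at most three, and let $\gamma(\xi)=(1,\xi,\xi^2,\xi^3)\in V^*$ be evaluation at $\xi$. Fix $C>0$ and a finite symmetric set $\mathcal D$ of nonzero integers, and put
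$$\Gamma=\{d\gamma(\xi):\;d\in\mathcal D,\;|\xi|\le C\}.$$
A \emph{system} is a standard probability space $X$ with a measure preserving action $(T_B)_{B\in V}$. Each $y\in L^2(X)$ has a spectral measure on $V^*$, and we write $my$ for the result of applying the spectral multiplier $m$ to $y$. We call a real $y$ \emph{admissible} if its spectral measure has bounded density with respect to arc length on $\Gamma$, and
$$\|my\|_4^4\le3\|my\|_2^4$$
for each smooth $m$ with $m(-s)=\overline{m(s)}$.

\begin{theorem}\label{gauss}
Every admissible function has a Gaussian distribution.
\end{theorem}

The prototype for such a statement is the theorem of Foia\c s and Str\u atil\u a \cite{FS} on Kronecker sets. The analogue for the parabola is false, since quadratic Weyl sums have a non-Gaussian limit law \cite{Ma}. We deduce Theorem \ref{main} from Theorem \ref{gauss} in Section \ref{deduce}.

\section{Notation}

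The relation $A\lesssim B$ means $A\le CB$. The constant may depend on the coefficients, on Lebesgue exponents and on the arbitrarily small number $\epsilon$, but not on the scales. The letter $c$ in an exponent is a small positive constant. The torus $\T^n$ carries Haar probability measure, and $\|t\|$ is the distance from $t\in\R$ to $\Z$. An inequality in $L^p(\R^n)$ for functions with prescribed Fourier supports will also be used for periodic functions. This is justified by multiplying with a wide band limited cutoff.

\section{Overview of the argument}

We will show that $N^{-1/2}(f_1,\ldots,f_{10})$ is asymptotically Gaussian, and that the product of its entries is uniformly integrable on the minor arcs. These arcs then contribute a Gaussian moment, which counts the paired solutions.

The first step is to translate the variables, a device of Wooley \cite{W1} that was applied to incomplete Vinogradov systems in \cite{BW}. This restores the missing linear term. The price is a weight $M$ that counts integer points near a parabola. Using decoupling, we prove bounds without $N^\epsilon$ loss for cubic Weyl sums in $L^p$, $p<12$, and for the tail of $M$ slightly beyond the exponent $6$. Since $\frac{10}{12}+\frac16=1$, this is just enough.

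Theorem \ref{gauss} is proved in Sections \ref{lie}--\ref{end}. If it fails, a variational argument produces a system whose self-joinings near the diagonal form a Lie group. As in Ratner's work \cite{Ra}, we study how two nearby orbits separate. By passing repeatedly to larger balls, we find that they separate essentially only through linear changes of variable. A typical orbit then has many approximate affine symmetries. Bieberbach's commutator argument turns these into approximate periods, which a spectral measure with bounded density does not allow.

\section{From Gaussian fields to counting solutions}\label{deduce}

The next two results are proved in Sections \ref{cubic} and \ref{parab}.

\begin{proposition}\label{lam}
For $p<12$ we have
$$\Big\|\sum_{x=1}^Ne(\alpha_1x+\alpha_2x^2+\alpha_3x^3)\Big\|_{L^p(\T^3)}\lesssim N^{1/2}.$$
\end{proposition}

\begin{proposition}\label{tail}
Let $R$ be a quadratic polynomial whose coefficients are uniform on $\T^3$, and let $M=\#\{0\le j<N:\|R(j)\|\le1/N\}$. Then $\|M\|_p\lesssim1$ for $p<6$, and
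$$\P(M\ge m)\lesssim m^{-6-c},\qquad 1\le m\le N^{0.505}.$$
\end{proposition}

Multiplying either equation by a constant does not change $\mathfrak S\mathfrak J$. Taking integers $q_i$ proportional to $a_i/b_i$ and $d_i$ proportional to $b_i^3/a_i^2$, we may therefore assume that $a_i=d_iq_i^3$ and $b_i=d_iq_i^2$. The number of unpaired solutions can be squeezed between smoothly weighted counts. So it suffices to treat
$$f_i=\sum_xw_i(x/N)e(d_iP(q_ix)),\qquad P(z)=\alpha z^3+\beta z^2,$$
with $0\le w_i\in C_c^\infty(\R)$.

Let $\mathfrak M$ be the set of $(\alpha,\beta)$ for which some $q\le N^{0.01}$ satisfies $\|q\alpha\|\le N^{-2.99}$ and $\|q\beta\|\le N^{-1.99}$, and let $\mathfrak m$ be its complement. The complete sums are $O(q^{2/3+\epsilon})$ and the oscillatory integrals decay with exponent $1/3$, see \cite[Chapter 7]{Va}. Since $10/3>3$, both $\mathfrak S$ and $\mathfrak J$ converge absolutely, and the usual computation gives
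\begin{equation}\label{major}
\int_{\mathfrak M}f_1\cdots f_{10}=(\mathfrak S\mathfrak J+o(1))N^5.
\end{equation}
As usual, nonsingular local solutions, with the real one inside the box, make $\mathfrak S\mathfrak J$ positive.

\medskip
We now add two parameters. Let $Q$ be a cubic polynomial whose coefficients are uniform on $\T^4$. For $0\le j<N$ put $h_j=j|q_1\cdots q_{10}|$ and write, with coefficients modulo one,
$$Q(z+h_j)=u_0+u_1z/N+P_j(z),\qquad u_0\in\T,\quad|u_1|\le N/2,$$
where $P_j$ has only cubic and quadratic terms. Set $u^{(j)}=(u_0,u_1,h_j/N)$. Fix a smooth $\varphi\ge0$ supported in $[-1,1]$ with integral one. Translation by $h_j$ preserves the law of $Q$, so for each bounded $F$ on $\T^2$
\begin{equation}\label{lift}
\int_{\T^2}F(P)=\E\sum_{0\le j<N}\varphi(u^{(j)}_1)F(P_j).
\end{equation}
The polynomial $j\mapsto Q'(h_j)$ has uniform coefficients. Hence the sum has at most $M$ nonzero terms, with $M$ as in Proposition \ref{tail}.

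Let $V$ act by $T_BQ=Q+B(\cdot/N)$, take $\mathcal D=\{\pm d_i\}$ and $C$ large, and put
$$y_i(Q)=N^{-1/2}\sum_{z\in q_i\Z,\;|z|\le CN}e(d_iQ(z)).$$
The frequencies of $y_i$ are the points $d_i\gamma(z/N)$. We have $N^{-1/2}f_i(P_j)=m_{i,u^{(j)}}y_i(Q)$, where
$$m_{i,u}(\xi)=w_i\Big(\frac{\xi-u_2}{q_i}\Big)e\big(-d_iu_0-d_iu_1(\xi-u_2)\big).$$
Only $u$ in a fixed compact set matter. By Fourier inversion, the functions $m_{i,u}y_i$ and their derivatives in $u$ are all bounded by a single weighted average $Y$ of translates of the $|y_i|$. Proposition \ref{lam} gives $\|Y\|_p\lesssim1$ for $p<12$.

\begin{lemma}\label{ui}
For $\lambda\ge1$, the subset of $\mathfrak m$ where $\max_i|f_i|\ge\lambda N^{1/2}$ has measure $\lesssim\lambda^{-10-c}$.
\end{lemma}
\begin{proof}
Suppose $\lambda\le N^{0.251}$. By \eqref{lift}, for each small $\kappa>0$ the measure is
\begin{align*}
&\lesssim\lambda^{2-\kappa}\P(Y\ge\lambda)+\E M1_{M\ge\lambda^{2-\kappa}}\\
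&\lesssim\lambda^{-10-\kappa+\epsilon}+\lambda^{-(2-\kappa)(5+c)}+N^{-2.525+\epsilon}.
\end{align*}
This is acceptable when $\kappa$ is small enough.

For larger $\lambda$ write $\lambda=N^{1/2}/v$. We use Baker's form of Weyl's inequality \cite[Theorem 5.1]{Ba}: if a cubic Weyl sum of length $O(N)$ has modulus at least $N/v\ge N^{3/4+\epsilon}$, then its coefficients satisfy $\|q\alpha_j\|\lesssim v^3N^{\epsilon-j}$ for some $q\lesssim v^3N^\epsilon$. After partial summation, this shows that our set has measure $\lesssim v^9N^{\epsilon-5}=\lambda^{-10}N^\epsilon/v$. It also shows that the set is empty unless $v\gtrsim N^{1/400}$.
\end{proof}

\begin{lemma}\label{clt}
The vector $N^{-1/2}(f_1,\ldots,f_{10})$ on $\T^2$ converges in law to a centered Gaussian vector $(g_i)$ with $\E g_ig_j=\lim N^{-1}\int f_if_j$.
\end{lemma}
\begin{proof}
Any four distinct vectors $\gamma(\xi)$ are linearly independent. So if four points of $\Gamma$ sum to zero, then either they cancel in pairs or they all have the same $\xi$. It follows that each $y=\sum_i\operatorname{Re}(m_iy_i)$ satisfies $\|y\|_4^4\le3\|y\|_2^4+O(1/N)$. The laws of the band limited processes $B\mapsto(y_i(T_BQ))_i$ are tight, and in any limit all such combinations are admissible. By Theorem \ref{gauss}, the processes converge to a Gaussian process. For each $u$ the limit of $(m_{i,u}y_i)_i$ is the same Gaussian vector $(g_i)$. Its covariance is as stated, since $d_iz^3+d_jz'^3=d_iz^2+d_jz'^2=0$ forces $z=z'$, and also $d_i=-d_j$ unless $z=0$.

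Let $\Phi$ be bounded and Lipschitz. We must show that the weight in \eqref{lift} does not bias the mean of $\Phi$. A partition of unity in $u$ of mesh $\eta$ lets us freeze $u$, with error $O(\eta\,\E MY)=O(\eta)$. So it suffices to prove that, for fixed $u$ and smooth compactly supported $\psi$, the covariance of
$$\Psi=\Phi((m_{i,u}y_i)_i)\quad\text{and}\quad M_\psi=\sum_j\psi(u^{(j)})$$
tends to zero. By Poisson summation,
$$M_\psi=\frac1N\sum_j\sum_{a,l\in\Z}\widehat\psi(a,l/N,h_j/N)\,e(aQ(h_j)+lQ'(h_j)),$$
where the transform is in the first two variables. The nonconstant characters here are distinct. Thus, up to an error that is small in $L^2$ when $A$ is large, $M_\psi-\E M_\psi$ is a function of bounded $L^2$ norm with spectrum in
$$\Sigma=\{a\gamma(\xi)+t\gamma'(\xi):\;a\in\Z,\;|a|\le A,\;A^{-1}\le|t|\le A,\;|\xi|\le C\}.$$
We may therefore apply to $\Psi$ any smooth multiplier that equals one on $\Sigma$. It remains to see that the limiting spectral measure of $\Psi$ gives no mass to $\Sigma$. By the Wiener chaos expansion, it is absolutely continuous with respect to a sum of convolution powers $\sigma^{*n}$, $n\ge0$, of arc length on $\Gamma$. For $n\le2$ the support of $\sigma^{*n}$ misses $\Sigma$, since there is a cubic that vanishes at two given points and has a simple zero at $\xi$. For $n\ge3$ the measure $\sigma^{*n}$ is absolutely continuous on a finite union of hyperplanes, while $\Sigma$ has dimension two.
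\end{proof}

The measure of $\mathfrak M$ tends to zero, so the two lemmas give
$$N^{-5}\int_{\mathfrak m}f_1\cdots f_{10}\to\E g_1\cdots g_{10}=\sum_{\text{pairings}}\prod_{\{i,j\}}\E g_ig_j.$$
Only $O(N^4)$ solutions are paired in two ways. Hence the right side is $\lim N^{-5}\mathcal N_0(N)$, with solutions counted with their weights. Together with \eqref{major}, this proves Theorem \ref{main}.

\section{Cubic Weyl sums below the critical exponent}\label{cubic}

We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}, in the form given in \cite{GLYZ}. Split $[0,1]$ into $K$ equal intervals $J$. If $\widehat{F_J}$ is supported in a fixed dilate of the $K^{-1}\times K^{-2}\times K^{-3}$ box around $\{(t,t^2,t^3):t\in J\}$, then
\begin{equation}\label{bdg}
\Big\|\sum F_J\Big\|_{12}\lesssim K^\epsilon\Big(\sum\|F_J\|_{12}^2\Big)^{1/2}.
\end{equation}
The C\'ordoba--Fefferman inequality in the first two variables gives
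\begin{equation}\label{cf}
\Big\|\sum F_J\Big\|_4^2\lesssim\Big\|\sum|F_J|^2\Big\|_2.
\end{equation}
For decoupling without $\epsilon$ loss in the case of the parabola, see \cite{Du} and the references there.

\begin{proof}[Proof of Proposition \ref{lam}]
Let $4<p<12$. The norm of a Weyl sum over an interval depends only on the length, so by binary expansion we may restrict to powers of two. Let $D$ be the best constant for lengths up to some bound, and let it be attained at $N$. Fix a large power of two $K$. We may assume $N\ge K$. Divide the sum by $N^{1/2}$ and split it into $K$ equal pieces, $f=\sum f_J$. Then $\|f\|_p=D$ and $\|f_J\|_p\le DK^{-1/2}$.

We claim that for arbitrary translations $\beta_J$
\begin{equation}\label{sq}
\Big\|\sum_J|f_J(\cdot-\beta_J)|^2\Big\|_{p/2}\lesssim1+K^{-2/p}D^2.
\end{equation}
Expand the squares. The diagonal contributes $1$. Group the other pairs $(x,x')$ into Whitney squares of side $N/K'$, on which $|x-x'|\sim N/K'$. For each dyadic $K'\ge K$ there are $O(K')$ squares, and each contributes a function of norm at most $D^2/K'$. On a square near $x_0$, the frequencies $(n_1,n_2)=(x-x',x^2-x'^2)$ satisfy
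$$|n_1|\sim N/K',\qquad|n_2-2x_0n_1|\lesssim(N/K')^2.$$
These regions have bounded overlap, even after a slight enlargement. Interpolating between $L^2$ and $L^\infty$ as in \cite{TVV}, we bound the sum over these squares by $K'^{1-4/p}K'^{2/p}D^2/K'$. Summing in $K'$ proves \eqref{sq}.

Choose kernels $\phi_J$ with bounded $L^1$ norms and with Fourier supports in the rescaled boxes, such that $f_J=\phi_J*f_J$. Let $\eta=p^{-2}$. Given $\lambda>0$, put $t=\lambda K^{-1/2-\eta}$ and write
$$f=\sum\phi_J*(f_J1_{|f_J|\le t})+\sum\phi_J*(f_J1_{|f_J|>t})=f'_\lambda+f''_\lambda.$$
By Chebyshev's inequality,
$$D^p\lesssim\int_0^\infty\big(\lambda^{p-13}\|f'_\lambda\|_{12}^{12}+\lambda^{p-5}\|f''_\lambda\|_4^4\big)d\lambda.$$
By \eqref{bdg}, the first term contributes
$$\lesssim K^{5+\epsilon}K^{(1/2+\eta)(p-12)}\sum\|f_J\|_p^p\le K^{\epsilon-\eta(12-p)}D^p.$$
By \eqref{cf} and Jensen's inequality, the second contributes at most a constant times an average, over translations, of
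$$K^{(1/2+\eta)(p-4)}\sum_{J'}\int\sum_J|f_J(\cdot-\beta_J)|^2\,|f_{J'}(\cdot-\beta'_{J'})|^{p-2}.$$
H\"older's inequality and \eqref{sq} bound this by $K^{\eta(p-4)}(D^{p-2}+K^{-2/p}D^p)$. For large $K$ the multiples of $D^p$ can be absorbed, and $D\lesssim1$.
\end{proof}

\section{Integer points near a random parabola}\label{parab}

Here we prove Proposition \ref{tail}. We need two theorems.

The first is cone decoupling \cite{BD}. Suppose that $\widehat{F_J}$ is supported within $O(K^{-2})$ of $\{r(1,t,t^2):|r|\sim1,\;t\in J\}$. Then \eqref{bdg} holds with $12$ replaced by any $p\in[2,6]$.

The second is the trilinear restriction theorem \cite{BCT}. If $\widehat{F_1},\widehat{F_2},\widehat{F_3}$ are supported within $O(1/K)$ of three compact smooth surfaces with uniformly independent normals, then
\begin{equation}\label{bct}
\int_{|\theta|\le K}|F_1F_2F_3|\lesssim K^{\epsilon-3/2}\prod\|F_i\|_{L^2(\R^3)}.
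\end{equation}

We may assume that all lengths are powers of two. For an interval $I$ of $n$ integers put
$$Z(I,w)=\#\{j\in I:\|R(j)\|\le w\},\qquad Z^*(I,w)=\sum_{j\in I}(1+\|R(j)\|/w)^{-10}.$$
Their laws do not change if we move $I$ or add a constant to $R$. Let $D_p$ be the maximum of $\|Z(I,1/n)\|_p$ over $n\le N$.

\begin{lemma}\label{wide}
For $2\le p\le6$, $n\le N$ and $L\ge1$ we have $Z^*(I,L/n)\lesssim L+X$, where $\|X\|_p\lesssim L^{1/2+\epsilon}D_p$.
\end{lemma}
\begin{proof}
We may assume $L<n$. Majorize $(1+|x|)^{-10}$ by a comparable band limited function, periodize, and expand in the characters $e(lR(j))$. The term $l=0$ is $O(L)$. For dyadic $L\le L'\le n$, the smooth block $|l|\sim n/L'$ has the form
$$\frac L{L'}\sum_{j\in I}\psi(R(j)),\qquad|\psi(x)|\lesssim(1+n\|x\|/L')^{-2}.$$
Its frequencies $l(1,j,j^2)$ lie on the cone. Decouple $I$ into $L'$ intervals. The sum of $\psi(R(j))$ over each of them has norm $O(D_p)$. So the block has norm $\lesssim LL'^{\epsilon-1/2}D_p$, and we sum in $L'$.
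\end{proof}

\subsection{Moments below six}
We begin with a broad--narrow reduction in the manner of \cite{BG}. Let $w=1/N$ and $K_0=2^{100}$. Split $I$ into $K_0$ equal parts, and let $\operatorname{Br}(I)$ be the maximum of $\min_iZ(I_i,w)$ over triples of pairwise nonadjacent parts $I_1,I_2,I_3$. If $\operatorname{Br}(I)<Z(I,w)/2K_0$, then four parts contain half of the points, so one contains an eighth.

Start with $M\ge m$ and iterate this as long as $8^{-k}m>K_0$. If we never stop, we reach an interval of relative length $O(m^{-30})$ with two points. By pairwise independence this has probability $O(m^{-30})$. Hence, with $|I^{(k)}|=K_0^{-k}N$,
\begin{equation}\label{bn}
\P(M\ge m)\lesssim m^{-30}+\sum_{k\ge0}K_0^k\,\P\big(\operatorname{Br}(I^{(k)})\ge8^{-k}m/2K_0\big).
\end{equation}

Now let $I=[0,n)$, $1\le K\le m\le n$ and $W=K/n$. We let $\theta\in\R^3$ act by adding
$$U_\theta(j)=W(\theta_0+\theta_1j/n+\theta_2j^2/n^2)$$
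to $R$. Given $j_i\in I_i$, the set of $|\theta|\le1/2$ for which all three $\|(R+U_\theta)(j_i)\|$ are at most $w$ has measure $O((w/W)^3)$. It is empty unless the $j_i$ are counted by $T=Z(I,2W)$. Averaging over $\theta$, we find
\begin{equation}\label{tri}
\P(\operatorname{Br}(I)\ge m)\lesssim(nw)^3K^{-3}\,\E(T/m)^31_{\mathcal E},
\end{equation}
where $\mathcal E$ is the event that $\operatorname{Br}(I)\ge m$ for some $R+U_\theta$ with $|\theta|\le1/2$.

On $\mathcal E$ we have $T\ge m$. Also, $\P(\operatorname{Br}(I)\ge1)\lesssim(nw)^3$. So for $3<p<6$ Lemma \ref{wide} gives
$$\E\operatorname{Br}(I)^p\lesssim(nw)^3\big(K^p+K^{p/2-3+\epsilon}D_p^p\big).$$
For $I^{(k)}$ we have $nw=K_0^{-k}$. Thus \eqref{bn} yields $D_p^p\lesssim K^p+K^{p/2-3+\epsilon}D_p^p$. Choosing $K$ to be a large constant, we conclude that
\begin{equation}\label{first}
D_p\lesssim1,\qquad\E\operatorname{Br}(I)^p\lesssim(nw)^3,\qquad p<6.
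\end{equation}

\subsection{Going beyond six}
The gain comes from the rarity of four nearby points. For distinct integers $j_1,\ldots,j_4$, let $l\in\Z^4$ be the primitive relation among the vectors $(1,j_i,j_i^2)$, and call $\mathsf H=\max|l_i|$ the height. Note that $l_i$ is proportional to $\prod_{k\ne i}(j_i-j_k)^{-1}$.

\begin{lemma}\label{height}
The sum of $1/\mathsf H$ over the quadruples in an interval of length $n$ is $O(n^{2+\epsilon})$.
\end{lemma}
\begin{proof}
It suffices to show that $O(n^{2+\epsilon}Y)$ quadruples have height at most $Y\le n^3$. Fix $j_1,j_2,j_3$. Put $u=(j_3-j_1)(j_3-j_2)$, $v=(j_4-j_1)(j_4-j_2)$ and $e_0=\gcd(j_3-j_1,j_3-j_2)$. Since $l_3u=-l_4v$, we have $\gcd(u,v)\ge|u|/Y$. Write this gcd as $g_1g_2$ with $g_i\mid j_4-j_i$. There are $O(n^\epsilon)$ choices for $g_1,g_2$. The number $\gcd(g_1,g_2)$ divides $j_1-j_2$ and its square divides $u$, so it divides $e_0$. This leaves $\lesssim n^\epsilon(1+nYe_0/|u|)$ values of $j_4$. Summing over $j_1,j_2,j_3$ gives the preliminary bound $n^\epsilon(n^3+n^2Y)$.

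Each quadruple is a translated multiple of a primitive one with $j_1=0$. A primitive quadruple of size about $S$ has $O(n^2/S)$ such copies. When $S\le Y$, the preliminary bound, divided by the number of translates, shows that there are $O(S^{1+\epsilon}Y)$ of them. This is acceptable.

When $S>Y$, note that $l_1l_2l_3l_4$ is a square, so there are $O(Y^{2+\epsilon})$ vectors $l$. Each determines $O(1)$ primitive quadruples, as these lie on a line and a nonsingular conic in the projective plane. This is acceptable too.
\end{proof}

By \eqref{first}, the terms of \eqref{bn} with $|I^{(k)}|<N^{0.995}$ contribute $O(m^{\epsilon-6}N^{-0.005})$. So it remains to prove
\begin{equation}\label{goal}
\P(\operatorname{Br}(I)\ge m)\lesssim(nw)^3m^{-6-c},\qquad m\le n^{0.51}.
\end{equation}
We may assume that $m$ is large, and we take $K\sim m/(\log m)^2$. For each $\kappa>0$, Lemma \ref{wide} with $p$ close to $6$ shows that the event $T>K^{1+\kappa}$ contributes $O(K^{-3-2\kappa})$ to the expectation in \eqref{tri}. Thus \eqref{goal} will follow from
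\begin{equation}\label{goal2}
\P(\mathcal E)\lesssim K^{-3-c}.
\end{equation}

Split $I$ into $K$ intervals $J$, so that $|J|=1/W$. For $\mu\ge4$, say that $J$ is \emph{$\mu$-crowded} if there is a real quadratic $U$ with $|U|\le2W$ on $J$, such that $\|(R+U)(j)\|\le w$ for at least $\mu$ points $j\in J$.

Fix four points of $J$. The vector $(R(j_i))$ is uniform on the subtorus $l\cdot v=0$ of $\T^4$. If the four points belong to such a crowd, this vector has a real lift $v$ with $|v_i|\le3W$ and $|l\cdot v|\le4\mathsf Hw$. Each integer value of $l\cdot v$ has probability $O(W^3/\mathsf H)$, for a total of $O(W^3(w+1/\mathsf H))$. Since $|J|\gtrsim K^{0.96}$, Lemma \ref{height} gives
$$\P(J\text{ is }\mu\text{-crowded})\lesssim\mu^{-4}(|J|w+|J|^{\epsilon-1})\lesssim\mu^{-4}K^{-0.95}.$$

The set of $\theta$ with $|U_\theta|\le W$ on $J$ is essentially a $1\times K\times K^2$ box. Take a nonnegative Schwartz majorant of its normalized indicator, with Fourier support in the dual box. Let $G_{J,\mu}$ be the convolution of this majorant with $\mu1_{\{J\text{ is }\mu\text{-crowded}\}}$. Then
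\begin{equation}\label{G}
G_{J,\mu}\lesssim\min(\mu,Z^*(J,W)),\qquad\E G_{J,\mu}^q\lesssim\mu^{q-4}K^{-0.95},\quad q\ge1.
\end{equation}
Intervals with fewer than four points account for at most $3K$ points. So on $\mathcal E$ there are nonadjacent parts $I_1,I_2,I_3$ and dyadic $\mu_i\ge4$ such that
$$S_i:=\sum_{J\subset I_i}G_{J,\mu_i}\gtrsim K\log K,\qquad i=1,2,3.$$
We fix these choices, at a logarithmic cost.

We now separate high and low frequencies, as in \cite{GSW}. Let $1\le\rho\le K$. By \eqref{G}, the average of $S_i$ against a rapidly decaying weight at scale $\rho$ in $\theta$ is $\lesssim K+\rho^{-1}Z^*(I,\rho W)$. By Lemma \ref{wide},
\begin{equation}\label{low}
\text{this average is $O(K)$ outside an event of probability $O((K\rho)^{\epsilon-3})$.}
\end{equation}
Take $\rho=K^{\kappa}$ with $\kappa$ small, and obtain $S_i'$ from $S_i$ by smoothly removing the frequencies below $1/\rho$. By \eqref{low}, it suffices to bound the probability that $|S_i'|\ge K$ for all $i$.

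The spectrum of $S_i'$ lies within $\rho^{O(1)}K^{-2}$ of the part of the cone over $I_i$ where $1/\rho\lesssim|r|\lesssim1$. The spectra of its summands overlap at most $\rho^{O(1)}$ times, even after thickening by $1/K$. After cutting into $\rho^{O(1)}$ pieces and rescaling, we may apply both quoted theorems with a loss of $\rho^{O(1)}$.

If some $\mu_i\le K^{0.46}$, then cone decoupling and \eqref{G} give
$$\P(|S_i'|\ge K)\lesssim\rho^{O(1)}K^{-6}K^3\mu_i^2K^{-0.95}\le\rho^{O(1)}K^{-3.03}.$$
Otherwise let $V_i$ be the weighted average of $\sum_{J\subset I_i}G_{J,\mu_i}^2$ at scale $K$. By \eqref{bct} and local orthogonality, the mean of $|S_1'S_2'S_3'|$ over $|\theta|\le K$ is $\lesssim\rho^{O(1)}(V_1V_2V_3)^{1/2}$. By \eqref{G}, and \eqref{low} at scale $K$, we have $V_i\lesssim\mu_iK$ outside an event of probability $O(K^{-5})$. Also $\E V_i\lesssim K^{0.05}\mu_i^{-2}$. So away from that event the integral of $V_i^{3/2}$ is $\lesssim K^{0.55}\mu_i^{-3/2}\le K^{-0.14}$. The probability in question is then
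$$\lesssim K^{-5}+\rho^{O(1)}K^{-3.14}.$$
For small $\kappa$ this proves \eqref{goal2}, and with it Proposition \ref{tail}.

\section{A Lie group of symmetries}\label{lie}

We turn to Theorem \ref{gauss}. Call $z\in L^4(X)$ \emph{tame} if its spectrum lies in $\Gamma$ and $\|mz\|_4\lesssim_z\|m\|_{L^2(\Gamma)}$ for smooth $m$. The bound then extends to all bounded $m$. Let $H$ be the closure of the tame functions in $L^2(X)$.

\begin{lemma}\label{wick}
Let $\E_0$ be conditional expectation on the invariant sets. For tame $z_i$, and $C_{ij}=\E_0z_iz_j$, we have
$$\E_0z_1z_2z_3z_4=C_{12}C_{34}+C_{13}C_{24}+C_{14}C_{23}.$$
\end{lemma}
\begin{proof}
Cut $\Gamma$ into arcs $\tau$ over dyadic intervals of length $\delta$, and write $z_i=\sum z_{i,\tau}$. Each piece has $L^4$ norm $O(\delta^{1/2})$. A quadruple of arcs contributes only if it splits into pairs $\tau,-\tau$, or if all four arcs lie over one interval. Quadruples of the latter kind contribute $O(\delta)$ in $L^1$.

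So it suffices to show that $g_\delta=\sum_\tau z_{1,\tau}z_{2,-\tau}$ tends to $C_{12}$ in $L^2$. For $\delta'<\delta$, the difference $g_\delta-g_{\delta'}$ has $O(\delta/\delta'^2)$ terms of norm $O(\delta')$, each orthogonal to all but $O(1)$ others. Hence $g_\delta$ converges. The limit has spectrum $\{0\}$, and $\E_0g_\delta=C_{12}$.
\end{proof}

If $y$ is admissible, the lemma shows that $\E_0(my)^2$ has zero variance. So $y$ is admissible, with the same spectral measure, on almost every ergodic component. In an ergodic system the lemma extends to $H$, and every real element of $H$ with bounded spectral density is admissible.

A \emph{joining} is a $V$-invariant probability measure $\lambda$ on $X\times X$ with the given marginals. It defines a contraction $J_\lambda$ on $H$ by
$$\langle J_\lambda z,z'\rangle=\int z(x)\overline{z'(x')}\,d\lambda.$$
We identify automorphisms of $X$ with the unitary operators that they induce.

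\begin{proposition}\label{group}
Suppose that Theorem \ref{gauss} is false. Then there is an ergodic system with $H\ne0$, and a Lie group $G$ of its automorphisms, with the following properties. The group $G$ contains the action of $V$ in its center, and acts continuously and faithfully on $H$. If $\lambda_n$ are ergodic joinings and $J_{\lambda_n}\to I$ weakly, then $J_{\lambda_n}\in G$ for large $n$, and $J_{\lambda_n}\to I$ in $G$.
\end{proposition}
\begin{proof}
After rescaling a counterexample, we find $\Phi(t)=\cos(t+\theta)$ such that
$$F(y)=\E\Phi(y)-\Phi(0)e^{-\|y\|_2^2/2}$$
is positive for some admissible $y$. The laws of admissible processes with a given bound on the spectral density form a compact set. So $F$ attains a maximum $F_*>0$ on this set, and it does so in an ergodic system.

We first show that there are few maximizers. Let $Y$ be one, in any ergodic system. For real $v\in H$,
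$$\frac{d^2}{dt^2}F(Y+tv)\Big|_{t=0}=-F_*\|v\|_2^2+\mathcal K(v),$$
$$\mathcal K(v)=-\E\Phi(Y)(v^2-\|v\|_2^2)-\Phi(0)e^{-\|Y\|_2^2/2}\langle Y,v\rangle^2.$$
If $v_i$ are real and orthonormal, Lemma \ref{wick} shows that the functions $v_iv_j-\delta_{ij}$, $i\le j$, are orthogonal with bounded norms. By Bessel's inequality, $\mathcal K$ has bounded Hilbert--Schmidt norm.

Let $y$ and $y+v$ be maximizers within $\epsilon_0$ of $Y$. The segment between them consists of competitors, so the second derivative of $F$ is nonnegative somewhere on it. Since $\|\cdot\|_3\lesssim\|\cdot\|_2$ on $H$, we get $\mathcal K(v)\ge(F_*-O(\epsilon_0))\|v\|_2^2$. Fix $\epsilon_0$ small in terms of $F_*$. Then $\|v\|_2\lesssim\|\pi v\|_2$, where $\pi$ projects onto the boundedly many eigenvectors of $\mathcal K$ with eigenvalue at least $F_*/4$. Hence the maximizers within $\epsilon_0$ of $Y$ form a compact set, with packing numbers bounded independently of the system.

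Fix $Y$. In an ergodic extension, let $E_j$ be the set of maximizers joined to $Y$ by a chain of maximizers with at most $j$ steps of length at most $\epsilon_0$. It is compact, and its $1/l$-packing number is bounded in terms of $j,l$. Maximize these numbers one at a time along a tower of ergodic extensions, and take the inverse limit. Then $E=\bigcup E_j$ acquires no new point in any further ergodic extension, since a new point would increase some packing number. Let $X'$ be the factor generated by $E$. It has the same property, because two ergodic extensions of $X'$ have a common one.

Consider an ergodic joining of $X'$ in which the two copies of $Y$ are within $\epsilon_0$. The two copies of $E$ then coincide, so the joining is the graph of an automorphism. Let $\mathcal A$ be the group of automorphisms of $X'$ that commute with $V$. An element of
$$\mathcal U=\{a\in\mathcal A:\|aY-Y\|_2\le\epsilon_0\}$$
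maps $E_j$ isometrically into $E_{j+1}$, and so does its inverse. So $\mathcal U$ is compact, and $\mathcal A$ is locally compact.

By the Gleason--Yamabe theorem \cite{Ta}, $\mathcal A$ has an open subgroup $\mathcal A'$ with arbitrarily small compact normal subgroups $\mathcal C$ such that $\mathcal A'/\mathcal C$ is a Lie group. Choose $z_1=Y,z_2,\ldots,z_k\in H$ and $\eta<\epsilon_0/3$ so that every $a\in\mathcal A$ moving each $z_i$ by at most $3\eta$ lies in $\mathcal A'$. Choose $\mathcal C$ moving each $z_i$ by less than $\min(\eta,\|Y\|_2/2)$. Let $X$ be the factor generated by the $\mathcal C$-invariant elements of $H$, and let $G$ be $\mathcal A'$ modulo the kernel of its action on $X$.

Given $\lambda_n$ as in the statement, lift them to ergodic joinings of $X'$. For large $n$ the lifts are graphs of elements of the compact set $\mathcal U\cap\mathcal A'$. Each limit point of these elements acts trivially on $X$, which finishes the proof.
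\end{proof}

For the rest of the paper we fix such $X$ and $G$, and seek a contradiction.

\section{The choice of an abelian subgroup}\label{alg}

We view the Lie algebra $\gw$ of $G$ as a space of symmetric operators $A$ on the smooth vectors of $H$, with $e(tA)\in G$. The elements of $V$ are the operators $hP(\xi)$, $\deg P\le3$, where $h$ and $\xi$ are the multipliers that equal $d$ and $\xi$ at $d\gamma(\xi)$.

Let $\ga$ be an abelian subalgebra containing $V$, with basis $a_1,\ldots,a_D$, and let $\gz$ be its centralizer in $\gw$. Let $\cI$ be the ideal of real polynomials $p$ with $p(a)=0$. Let $\cS\subset\ga^*$ be its real zero set, which contains the joint spectrum of $\ga$, and let $T_s$ be the Zariski tangent space at $s\in\cS$. Since $h$ satisfies a polynomial with simple nonzero roots, $h^{-1}$ and $\xi$ belong to the algebra $\R[a]$. In particular, $\xi$ is a polynomial function on $\cS$.

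A \emph{derivation} is a linear map $\delta:\ga\to\gz$ such that
\begin{equation}\label{der}
\sum_j\partial_jp(a)\,\delta a_j=0,\qquad p\in\cI.
\end{equation}
It extends to $\R[a]$ by the Leibniz rule, and $\delta h=0$. A \emph{biderivation} is a bilinear map $\ga\times\ga\to\gz$ that is a derivation in each variable. A vector $t\in\ga^*$ is \emph{based at} $\xi_0$ if there is $s\in\cS$ with $\xi(s)=\xi_0$ such that either $t\in T_s$, or $t$ is a multiple of $s-s'$ for some $s'\in\cS$ that agrees with $s$ on $V$.

\begin{proposition}\label{good}
We can choose $\ga$ so that

(i) every biderivation vanishes,

(ii) no nonzero vector is based at two different points,

(iii) every derivation takes values in $\ga$.
\end{proposition}
\begin{proof}
We first arrange (i) and (ii). The \emph{degree} of a nonzero $A\in\gw$ is the largest $n$ such that $A,A\xi,\ldots,A\xi^n\in\gw$. It is less than $\dim\gw$, as $\xi$ has no eigenvectors. Choose $A_1,A_2,\ldots$ in turn, with $A_j$ of maximal degree $n_j$ subject to $A_iA_j=A_jA_i=0$ for $i<j$. Stop when no such element has degree at least $4$. Let $\ga$ be spanned by $V$ and the $A_j\xi^l$, $l\le n_j$.

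Let $\beta$ be a biderivation. Suppose that its values are annihilated by $A_1,\ldots,A_{j-1}$. Put $n=n_j$, $b=h\beta(A_j,\xi)$ and $b'=hA_j\beta(\xi,\xi)$. Then
$$\frac{\beta(A_j\xi^l,h\xi^{i+1})}{i+1}=b\xi^{l+i}+lb'\xi^{l+i-1}\in\gw,\qquad0\le l\le n,\quad0\le i\le2.$$
Each value $1\le l+i\le n+1$ occurs for two values of $l$. This is where we need cubic polynomials. It follows that $b\xi^k\in\gw$ for $k\le n+1$, and that $b'\xi^k\in\gw$ for $k\le n$. By maximality $b=0$. The case $l+i=n+2$ now gives $b'\xi^{n+1}\in\gw$, so $b'=0$.

Similarly $\beta(\xi,A_j)=0$. Then $\beta(A_j,A_j)\xi^k\in\gw$ for $k\le2n$, so $\beta(A_j,A_j)=0$. For $i\ne j$, differentiating $A_jA_i=0$ gives $A_j^2\beta(A_i,\cdot)=0$, and hence $A_j\beta(A_i,\cdot)=0$. The same holds in the other variable. Thus $A_j$ annihilates all values of $\beta$.

By induction this is true for every $j$. Now a nonzero $h^2\beta(\xi,\xi)$ or $\beta(A_i,A_j)$ would have degree at least $4$, against the stopping rule. This proves (i).

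If $t$ is based at $\xi_0$, its restriction to $V$ is a multiple of $P\mapsto P'(\xi_0)$. If $t$ is also based at $\xi_1\ne\xi_0$, it therefore vanishes on $V$. Then $t(A_j\xi^l)=\xi_0^lt(A_j)=\xi_1^lt(A_j)$, so $t=0$. This proves (ii).

Now take $\ga\supset V$ of maximal dimension subject to (i) and (ii), and let $\delta$ be a derivation. The map $(a,b)\mapsto i[\delta a,\delta b]$ is a biderivation, so $\ga'=\ga+\delta\ga$ is abelian. The identities \eqref{der} are among the relations of $\ga'$.

Let $\beta$ be a biderivation of $\ga'$. It vanishes on $\ga\times\ga$ by (i). Applying it to \eqref{der}, we see that $\beta(\delta\cdot,\cdot)$ and $\beta(\cdot,\delta\cdot)$ are biderivations of $\ga$, so they vanish. The same then holds for $\beta(\delta\cdot,\delta\cdot)$. Thus $\ga'$ satisfies (i).

If $t\in(\ga')^*$ is based at two points, it vanishes on $\ga$ by (ii). The relations \eqref{der} then show that $t\circ\delta$ is a tangent vector to $\cS$ based at both points, so it vanishes too. Thus $\ga'$ satisfies (ii), and $\ga'=\ga$.
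\end{proof}

Fix this $\ga$. Let $\cL$ be the closed group of linear maps of $\ga$ that preserve $\cI$. By (iii), its Lie algebra is the space of all derivations.

\section{Comparing orbits on large balls}\label{orb}

We realize $X$ as a compact metric space with a continuous action $(T_B)_{B\in\ga}$. The word ergodic still refers to $V$. Call $z\in H$ \emph{regular} if it is tame, smooth for $\gz$, and has compact spectrum in $\ga^*$. Convolving first on $G$ and then on $\ga$ shows that regular functions are dense.

For a finite tuple $y$ of regular functions, define the \emph{defect} of a contraction $J$ by
$$d(J)^2=2\|y\|_2^2-2\operatorname{Re}\langle Jy,y\rangle.$$
For a joining, $d(J_\lambda)$ is the $L^2$ distance between the two copies of $y$. By Proposition \ref{group} we can fix $y$ and $\epsilon_0>0$ with two properties. First, $\psi\mapsto\psi y$ is injective on $\gz$. Second, if $\lambda$ is ergodic, $J_\lambda$ commutes with $\ga$ and $d(J_\lambda)\le\epsilon_0$, then
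\begin{equation}\label{near}
J_\lambda=e(\psi),\qquad\psi\in\gz,\quad|\psi|\lesssim d(J_\lambda).
\end{equation}
Let $\sigma$ be the spectral measure of $y$ on $\cS$. Its $\xi$-marginal has bounded density. Write
$$u_x(B)=y(T_Bx),\qquad d_r(u,u')^2=\operatorname*{Avg}_{|B|\le r}|u(B)-u'(B)|^2.$$

The ergodic theorem and Egorov's theorem give a set $X_0$ of measure greater than $1/2$ with the following property. For each $F$ in a prescribed countable list and each rational box $Q$, the mean of $F(T_Bx)$ over $rQ$ converges to $\E F$ as $r\to\infty$, uniformly on $X_0$. We put in the list a dense set of continuous functions $F$, and the functions $|z-F|^4$. Here $z$ runs through a countable dense family of regular functions, which contains the entries of $y$ and is closed under the countably many operations used below.

\subsection{Limits}
Take $x_n,x_n'\in X_0$, elements $g_n,g_n'\to I$ of $\cL$, and $r_n\to\infty$. Push Lebesgue measure forward by
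$$B\mapsto(B,\;T_{r_ng_nB}x_n,\;T_{r_ng_n'B}x_n').$$
Along a subsequence we get a limit $dB\otimes\lambda_B$, where each $\lambda_B$ is an $\ga$-invariant joining. By our choice of list, products of up to four functions from the family pass to the limit. Put $J(B)=J_{\lambda_B}$.

\begin{lemma}\label{prof}
(a) For almost every $B$, the operator $J(B)$ commutes with $\ga$ and is the operator of an ergodic joining.

(b) For $p\in\cI$ and regular $z,z'$ we have, in the sense of distributions,
$$\sum_j\partial_{B_j}\langle J(B)z,\partial_jp(a)z'\rangle=0.$$
\end{lemma}
\begin{proof}
By density we may take $z,z'$ from the family. The functions $u=z(T_{g_nB}x_n)$ and $u'=z'(T_{g_n'B}x_n')$ have Fourier support in a fixed compact part of $\cS$. Write
$$p(s)-p(s')=\sum_j(s_j-s_j')q_j(s,s'),\qquad q_j(s,s)=\partial_jp(s).$$
The bilinear differential expressions in $u,\overline{u'}$ with symbols $q_j$ form a divergence free vector field. Rescaling and passing to the limit gives (b).

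For (a), it suffices to prove that the $V$-invariant part of $z(x)\overline{z'(x')}$ is constant for $\lambda_B$. Split $z=\sum z_I$ smoothly according to intervals of length $\ell$ in $\xi$. Convolve $z_I(x)\overline{z'(x')}$ along $V$ with a kernel of integral one and Fourier support in the ball of radius $1/\rho\ll\ell$, and call the result $Z_I$. Only the part of $z'$ near $I$ contributes, so tameness gives $\|Z_I\|_2\lesssim\ell$. The sum $\sum Z_I$ has the same invariant part as $z\overline{z'}$.

Before the limit, $Z_I$ corresponds to a function with frequencies $s-s'$. Here $s,s'\in\cS$ are bounded, $\xi(s)$ is near $I$, and $s-s'$ is $O(1/\rho)$ on $V$. As $\rho,n\to\infty$, the directions of these frequencies accumulate only at vectors based near $I$. So by Proposition \ref{good}(ii), if $I,I'$ are at least $10\ell$ apart and $\rho$ is large, the two functions have frequencies in closed cones that meet only at the origin.

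We conclude by compensated compactness \cite{Tar}. Rescale the two functions by $r_n$ and multiply them by a band limited Schwartz function $\phi$. Their Fourier transforms converge locally uniformly, and their supports meet in a fixed bounded set. So their inner product converges to that of the weak limits. In other words,
$$\int|\phi|^2\operatorname{Cov}_{\lambda_B}(Z_I,Z_{I'})\,dB=0.$$
Only $O(1/\ell)$ pairs remain, so $\int|\phi|^2\operatorname{Var}_{\lambda_B}(\sum Z_I)\,dB\lesssim\ell$. Let $\ell\to0$.
\end{proof}

Call any measurable family $J(B)$ satisfying (a) and (b) a \emph{profile}. A \emph{model} is a profile of the form $e(b+\delta B)$, where $b\in\gz$ and $\delta$ is a derivation. Profiles are preserved by translations and dilations of $B$. By \eqref{der}, they are also preserved by left multiplication with models.

\begin{proposition}\label{rigid}
There is $\epsilon_1>0$ with the following property. If the defect of a profile has root mean square $\epsilon\le\epsilon_1$ on the unit ball, then $J(B)=e(b+\delta B)$ almost everywhere on $\ga$, for a model with $|b|+|\delta|\lesssim\epsilon$.
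\end{proposition}
\begin{proof}
Write $d(B)$ for the defect. Since $J(B)$ commutes with $\ga$, we have
$$d(B)^2=\int\eta(B,s)\,d\sigma(s),\qquad0\le\eta\le4.$$
By (b), for almost every $s$ the function $\eta(\cdot,s)$ is invariant under translations from $T_s^\perp$. If $|\xi(s)-\xi(s')|\ge\ell$, then $T_s^\perp+T_{s'}^\perp=\ga$ by Proposition \ref{good}(ii), and uniformly so by compactness. Fubini's theorem then gives
$$\int_{|B|\le1/2}\eta(B,s)\eta(B,s')\lesssim_\ell\int_{|B|\le1}\eta(B,s)\int_{|B|\le1}\eta(B,s').$$
For the other pairs we use $\eta\le4$. Altogether $\int_{|B|\le1/2}d^4\lesssim C_\ell\epsilon^4+\ell\epsilon^2$, so
\begin{equation}\label{L4}
\|d^2\|_{L^2(|B|\le1/2)}=o(\epsilon),\qquad\epsilon\to0.
\end{equation}

Next we linearize. Define $\psi(B)$ by \eqref{near} where $d\le\epsilon_0$, and put $\psi=0$ elsewhere. For regular $z,z'$,
$$\langle Jz,z'\rangle=\langle z,z'\rangle+2\pi i\langle\psi z,z'\rangle+O(d^2).$$
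Among the linear maps $\ga\to\gz$, the derivations are cut out by finitely many matrix coefficients of \eqref{der}. These define a first order system $\mathbb A\psi=0$ with constant coefficients. The second derivative of a smooth solution is a biderivation, so every solution is affine. In particular there are no plane wave solutions, and $\mathbb A$ is elliptic.

By (b) and \eqref{L4}, $\mathbb A\psi$ is $o(\epsilon)$ in $H^{-1}(|B|<1/2)$. Hence, for any sequence of profiles with $\epsilon\to0$, a subsequence of the functions $\psi/\epsilon$ converges in $L^2(|B|\le1/4)$ to an affine solution. Also, the set of $|B|\le1/2$ where $d>\epsilon_0$ has measure $o(\epsilon^2)$. So for small $\epsilon$, multiplication by a model with parameters $O(\epsilon)$ reduces the root mean square defect on $|B|\le1/4$ to at most $\epsilon/64$.

Iterate this around any center $|B_0|\le1/2$. The corrections are summable. They produce a model that approximates $J$ with error $O(\epsilon r^3)$ on the ball of radius $r$ about $B_0$. The parameters of the models for two centers at distance $r$ thus differ by $O(\epsilon r^2)$. So they do not depend on the center, and $J$ is a model on $|B|\le1/2$.

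Divide by this model. Suppose that there is a largest ball $\Omega$ about the origin on which $J=I$, and let $B_0\in\partial\Omega$. The function $\eta(\cdot,s)$ vanishes on the open set $\Omega+T_s^\perp$. This set contains $B_0$ unless the normal to $\Omega$ at $B_0$ lies in $T_s$, which happens for at most one value of $\xi(s)$. So the mean defect on small balls about $B_0$ tends to zero. By what we have proved, $J$ is a model near $B_0$. Models are real analytic, so this one is trivial. As $B_0$ was arbitrary, this contradicts the choice of $\Omega$.
\end{proof}

\subsection{Enlarging the ball}
A \emph{sample} is a function $u_x\circ g$ with $x\in X_0$ and $g\in\cL$.

\begin{lemma}\label{step}
There is $C_0$ such that for each $K\ge2$ and $\epsilon\le\epsilon_1$ there is $\eta>0$ with the following property. Let $r\ge1/\eta$, and consider a family of samples with $|g-I|\le\eta$ and with $d_r$-diameter at most $\epsilon$. After changing each $g$ by at most $C_0\epsilon/r$, we can split the family into $C_0$ parts of $d_{Kr}$-diameter at most $\epsilon$.
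\end{lemma}
\begin{proof}
Choose $O(1)$ points $b_i$ in a fixed countable dense subset of $\gz$, so that for each $b$ allowed by Proposition \ref{rigid} some $e(b_i)y$ is within $\epsilon/4$ of $e(b)y$. Fix a member $u_{x'}\circ g'$ of the family, and put $v_i(B)=(e(b_i)y)(T_{g'B}x')$. It suffices to show that for each member $v$ there are $i$ and a derivation $\delta=O(\epsilon)$ with
$$d_{Kr}(v\circ\exp(-\delta/r),v_i)\le\epsilon/2.$$
If this fails for a sequence $\eta\to0$, we pass to a limit profile, which is a model $e(b+\delta B)$. Near the point $rB$, composition with $\exp(-\delta/r)$ is translation by $-\delta B+o(1)$. So for this $\delta$ the left side tends to $\|e(b)y-e(b_i)y\|_2$, a contradiction.
\end{proof}

\begin{proposition}\label{classes}
Let $\epsilon,A>0$. For all large $R$ we can split $X_0$ into at most $R$ measurable classes, and choose $g_x\in\cL$ measurably with $|g_x-I|\le1/10$, so that
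$$d_r(u_x\circ g_x,u_{x'}\circ g_{x'})\le\epsilon,\qquad R\le r\le R^A,$$
whenever $x$ and $x'$ are in the same class.
\end{proposition}
\begin{proof}
Choose $K>2+C_0^{2A}$, then $\epsilon'$ small in terms of $K,\epsilon$, and then $r_0$ large. The functions $u_x$, $x\in X_0$, are bounded in $H^1(|B|\le r_0)$. So they split into finitely many families of $d_{r_0}$-diameter at most $\epsilon'$. Apply Lemma \ref{step} at the radii $r_j=K^jr_0$ until $r_j\ge R^A$, taking the corrections from a countable dense set. This produces $O(R^{1/2})$ classes.

The corrections made from stage $j$ onwards add up to $O(\epsilon'/r_j)$. Thus the lemma remains applicable. Since $\nabla u_x$ is bounded in mean square, these corrections move a sample by $O(\epsilon')$ in $d_{r_j}$. The radii between $r_{j-1}$ and $r_j$ cost a further factor $K^{D/2}$.
\end{proof}

\section{The proof of Theorem \ref{gauss}}\label{end}

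Apply Proposition \ref{classes} with $\epsilon=1/n$, $A=n$, and $R=R_n$ growing rapidly. Fix a band limited Schwartz function $\phi$ on $\ga$ with $\|\phi\|_2=1$. For $r=R^b$, let $\nu_b$ be the measure on $\ga^*$ whose density is $r^{-D}$ times the squared modulus of the Fourier transform of $\phi(\cdot/r)u_x$. It is supported within $O(1/r)$ of the spectrum of $y$, and for $x\in X_0$ it converges weakly to $\sigma$.

Put $C_1=D^2+2$. We can choose $x=x_n\in X_0$ so that the following hold for all integers $1\le a\le b\le n$.

\smallskip
(A) Let $\mathcal B_{a,b}$ be the set of $|\beta|\le R^b$ such that $T_\beta x$ is in the class of $x$ and $|g_{T_\beta x}-g_x|\le R^{-a}$. Then $\mathcal B_{a,b}$ has relative measure at least $R^{-C_1a}$.

\smallskip
(B) We have $\nu_b\times\nu_b\{|\xi(s)-\xi(s')|\le R^{-a}\}\le R^{1-a}$.

\smallskip
Indeed, each of these fails on a set of measure $O(1/R)$. For (A), refine the classes into $O(R^{1+aD^2})$ cells according to $g_x$. In an orbit ball of radius $R^b/2$, the points of one cell at which (A) fails have relative measure $O(R^{-C_1a})$. Now sum over the cells and average over the orbits. For (B), tameness gives $\E\nu_b(\xi\in I)^2\lesssim|I|^2$ when $|I|\ge R^{-b}$, and we use Markov's inequality.

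\medskip
Write $u=u_x$. From now on all objects are sequences in $n$, and limits are taken along a fixed ultrafilter. Let $\Lambda_b$ be the set of affine maps $\omega(B)=gB+\beta$ with $g\in\cL$, $|g-I|\lesssim1/R$ and $|\beta|\lesssim R^b$, such that
$$d_r(u\circ\omega,u)\to0\quad\text{whenever}\quad R^{b+1}\le r\le R^{O(1)}.$$
These sets form an increasing sequence of groups. By Proposition \ref{classes}, each $\beta\in\mathcal B_{a,b}$ is the translation part of an element of $\Lambda_b$ with $|g-I|\lesssim R^{-a}$.

The real sequences of size $R^{O(1)}$, modulo those smaller than every negative power of $R$, form a field $\mathbb F$. Let $\Delta\subset GL_D(\mathbb F)$ be the group of linear parts of $\bigcup\Lambda_b$.

\begin{lemma}\label{center}
If $\Delta$ is nontrivial, then so is its center.
\end{lemma}
\begin{proof}
Choose finitely many elements of some $\Lambda_b$ whose linear parts are not all trivial and have the same $\mathbb F$-span as $\Delta$. It suffices to show that these linear parts generate a nilpotent group, since its center then commutes with all of $\Delta$.

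An iterated commutator $\omega$ of $j$ generators has $|g-I|\lesssim R^{-j}$ and $|\beta|\lesssim R^{b+1-j}$. Take $j=b+2$, so that $\beta\to0$, and suppose that $g\ne I$ over $\mathbb F$. Then $r=|g-I|^{-1}$ is an allowed radius. With $\delta_0=\lim r(g-I)\ne0$, equidistribution on small boxes gives
$$d_r(u\circ\omega,u)^2\to\operatorname*{Avg}_{|B|\le1}\|e(\delta_0B)y-y\|_2^2>0.$$
This contradicts $\omega\in\Lambda_b$.
\end{proof}

We now produce periods. If $\Delta$ is trivial, set $\Pi=I$ and $a=1$. Otherwise choose $\omega=(g,\beta_0)\in\Lambda_{a-1}$, for some $a$, with $g\ne I$ central in $\Delta$, and set $\Pi=g-I$. Let $b\ge a$, and let $(g',\beta)$ be the element attached to $\beta\in\mathcal B_{a,b}$. Over $\mathbb F$, its commutator with $\omega$ is translation by
$$\Pi\beta-(g'-I)\beta_0=\Pi\beta+o(1).$$
So in both cases translation by $\Pi\beta$ lies in $\Lambda_b$. The sequence $\beta$ was arbitrary. Hence, with $\nu=\nu_{b+1}$,
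\begin{equation}\label{per}
\sup_{\beta\in\mathcal B_{a,b}}\int|e(\beta\cdot\Pi^Ts)-1|^2\,d\nu(s)\to0.
\end{equation}
Let $\Omega$ be any set with $\nu(\Omega)\gtrsim1$. By \eqref{per}, $|\int_\Omega e(\beta\cdot\Pi^Ts)\,d\nu|^2\gtrsim1$ on $\mathcal B_{a,b}$. Average this against a band limited majorant of the ball $|\beta|\le R^b$. Using (A), we get
\begin{equation}\label{conc}
\nu\times\nu\{(s,s')\in\Omega^2:\;|\Pi^T(s-s')|\lesssim R^{-b}\}\gtrsim R^{-C_1a}.
\end{equation}
If $\Pi=I$, this contradicts (B) for large $b$.

In the other case put $\delta=\log g$. Then $|\delta|\ge R^{-A_0}$ for some $A_0$ independent of $b$, and $|\Pi^Tt|\sim|\delta^Tt|$ for all $t$. Since $\delta$ is a derivation, $t(s)=\delta^Ts/|\delta|$ lies in $T_s$ for $s\in\cS$. The limit of $t(s)$ is not $\sigma$-almost everywhere zero, because $B\mapsto By$ is injective. So we may choose $\Omega$ on which $|t(s)|\gtrsim1$.

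We use the \L ojasiewicz inequality \cite[Section 2.6]{BCR}: if $F_1,F_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $F_1$ vanishes wherever $F_2$ does, then $|F_1|\lesssim|F_2|^\kappa$ for some $0<\kappa\le1$. By Proposition \ref{good}(ii) it gives
$$|\xi(s)-\xi(s')|\lesssim|t-t'|^\kappa$$
for bounded $s,s'\in\cS$ and bounded $t\in T_s$, $t'\in T_{s'}$ with $|t|\gtrsim1$. The support of $\nu$ is within $O(R^{-b})$ of $\cS$. So the pairs in \eqref{conc} satisfy
$$|\xi(s)-\xi(s')|\lesssim R^{-\kappa(b-A_0)}.$$
For large $b$ this contradicts (B) again. The system of Proposition \ref{group} therefore does not exist, which proves Theorem \ref{gauss} and completes the proof of Theorem \ref{main}.

\end{document}
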